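# Dissections of Polytopes: The Dehn–Sydler Theorem in All Dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two polytopes in a Euclidean space of any dimension can be dissected into one another if and only if they have the same volume and the same generalized Dehn invariants. This settles the Euclidean case of the generalized third problem of Hilbert, for which the published solutions reach dimension four. The main step shows that every linear relation among prisms is a sum of relations whose axes lie on a circular cone. It follows that an interval can be cancelled from a dissection, and the resulting stable problem is solved by functor homology. We also show that, from dimension five on, the invariants built from dihedral angles alone do not suffice.

## I. Introduction

We consider the problem of deciding when one polytope in $\mathbb R^n$ can be cut into finitely many polytopes and reassembled to give another. A dissection into a brick describes the points of a polytope by independent coordinates, and Tian, Vaishampayan and Sloane [1] used this to encode constant weight codes (see also [2]). In dimension three they could predict from the Dehn invariant that their dissection exists. They pointed out that no such criterion was available beyond dimension four.

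Dehn [3] answered Hilbert's third problem by finding an invariant other than volume. Sydler [4] proved that volume and the Dehn invariant are sufficient in dimension three, and Jessen [5] deduced the same in dimension four. Hadwiger [6] and Sah [7] defined Dehn invariants in all dimensions. Their sufficiency is the generalized third problem of Hilbert; see Dupont [8] and Goncharov [9, Conj. 6.3]. Recent accounts list it as open from dimension five on [10], [11]. We prove that Sah's invariants are sufficient in every dimension.

The proof has two parts. First we show that if $P\times[0,1]$ and $P'\times[0,1]$ are equidecomposable, then so are $P$ and $P'$. The obstruction is governed by relations among prisms. We control it by passing to a space on which the Lorentz group acts, and proving that the identity component acts trivially. Second, we compute what happens after multiplication by a cube of large dimension. Sydler's theorem is not used.

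Section II gives the definitions, the main theorem and the earlier results that we need. Section III explains the geometric idea, beginning in low dimensions. Section IV determines the relations among prisms. Section V completes the proof and gives some consequences, and Section VI concludes the paper.

## II. Background and Previous Results

A *polytope* in $\mathbb R^n$ is a finite union of $n$-simplices. Two polytopes are *equidecomposable* if they can be cut into finitely many pairwise congruent polytopes.

Let $S_c$ be the real vector space generated by the spherical polytopes in the unit sphere of $\mathbb R^c$, modulo cutting, isometries and suspensions. A suspension is a polytope whose cone is invariant under translation along a line. Thus $S_0=\mathbb R$, $S_2=\mathbb R\otimes_{\mathbb Z}(\mathbb R/\pi\mathbb Z)$, and $S_c=0$ for odd $c$.

**Definition 1** ([7]). For $1\le q\le n$, the $q$th *Dehn invariant* of a convex polytope $P\subset\mathbb R^n$ is
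$$
D_q(P):=\sum_{\dim f=q}\operatorname{vol}_q(f)\,[\angle(f,P)]\in S_{n-q},
$$
where $\angle(f,P)$ is the spherical polytope of directions that are perpendicular to the face $f$ and point into $P$. It extends additively to all polytopes.

The invariant $D_n$ is the volume, and $D_1$ for $n=3$ is Dehn's original invariant.

**Theorem 1.** *For every $n\ge1$, two polytopes $P,P'\subset\mathbb R^n$ are equidecomposable if and only if $D_q(P)=D_q(P')$ for $q=1,\ldots,n$.*

Throughout, homology has real coefficients and is that of discrete groups. A subscript $G$ denotes coinvariants, and $[r]$ raises degrees by $r$.

Let $V$ be a real vector space of dimension $n$. The *Steinberg module* $\mathrm{St}(V)$ consists of the finitely supported real functions on complete flags $0=F_0\subset\cdots\subset F_n=V$ that sum to zero when any one $F_i$, $0<i<n$, varies. An ordered basis gives an element $[v_1,\ldots,v_n]$, the alternating sum of the flags that it spans. This element depends only on the lines $\mathbb Rv_i$. Restriction of functions gives maps to $\mathrm{St}(B)$ for each hyperplane $B$, and to $\mathrm{St}(V/L)$ for each line $L$.

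We use the following classical facts.

**(B1)** *Solomon–Tits theorem* (see [8, Chap. 3], [10]). The poset of proper nonzero subspaces of $V$ has reduced homology $\mathrm{St}(V)$, concentrated in degree $n-2$. For $e\ne0$, restriction is an isomorphism
$$
\mathrm{St}(V)\to\bigoplus_{B\not\ni e}\mathrm{St}(B).
$$
The restriction of $f$ to $\mathrm{St}(V/\mathbb Re)$ is $(-1)^{n-1}$ times the sum of the projections of its components $f_B$. Dually, $\mathrm{St}(V)\cong\bigoplus_{L\not\subset H}\mathrm{St}(V/L)$ for a hyperplane $H$. The poset of proper nonempty geodesic subspaces of hyperbolic $d$-space is $(d-2)$-connected.

**(B2)** *Lusztig–Dupont sequence* ([12], [8, Chap. 3]). Grade
$$
C_q(V):=\bigoplus_{B\subset V}\Lambda^qB\otimes\mathrm{St}(V/B)
$$
by $\operatorname{codim}B$, with differential given by inclusion and restriction. This complex is exact except at $\dim B=q$. We write $\mathcal P^q(V)$ for the kernel there; $\mathcal P^0(V)=0$ if $V\ne0$. The flag complex, whose term of degree $r$ is
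$$
\bigoplus_{U_0\subsetneq\cdots\subsetneq U_r=V}\Lambda^qU_0, \tag{1}
$$
likewise has homology $\mathcal P^q(V)$, concentrated in degree $n-q$.

**(B3)** *Translational dissections* (Jessen–Thorup [13] and Sah [7]; in this form Dupont [12], [8, Chap. 4]). The $q$th Hadwiger invariant of an oriented convex polytope is the sum, over its $q$-faces, of the volume multivector of the face tensored with the Steinberg class of the cone along it. These invariants identify the group of polytopes modulo cutting and translation with $\bigoplus_{q=1}^n\mathcal P^q(V)$. In particular, $\mathcal P^1(V)$ is spanned by the classes of simplices $(v_0,\ldots,v_n)$, namely
$$
\sum_{i<j}(-1)^{i+j+1}(v_j-v_i)\otimes[v_l-v_i]_{l\ne i,j}. \tag{2}
$$
The group of polytopes in $\mathbb R^n$ modulo cutting and isometries is therefore $\bigoplus_{q=1}^n\Pi^q_{n-q}$, where
$$
\Pi^q_c:=(\mathcal P^q(\mathbb R^{c+q})\otimes\det)_{O(c+q)}.
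$$
Also $S_c=(\mathrm{St}(\mathbb R^c)\otimes\det)_{O(c)}$. Up to sign, $D_q$ is the map $\Pi^q_c\to S_c$ induced by the inclusion $\mathcal P^q(V)\subset\bigoplus_{\dim B=q}\Lambda^qB\otimes\mathrm{St}(V/B)$. By Zylev's theorem [14], polytopes with equal classes are equidecomposable.

Theorem 1 thus says that $\Pi^q_c\to S_c$ is injective for every $q\ge1$.

Several earlier ideas enter our proof. Jessen [5] reduced dimension four to dimension three by means of prisms. Dupont and Sah [15] reproved Sydler's theorem using Hochschild homology. Campbell and Zakharevich [16] studied Dehn invariants in derived form, and Galatius, Kupers and Randal-Williams [17] treated group homology as a commutative algebra. The method of Lemma 8, which computes stable homology of orthogonal groups by functor homology, is due to Djament and Vespa [18], [19]. The principal new ingredient is Theorem 2 below.

## III. The Geometric Interpretation

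We regard $x\in\mathcal P^q(V)$ as a function on flags $F_q\subset\cdots\subset F_n$ with values in $\Lambda^qF_q$. For $n>q$, restriction to the flags with $F_{n-1}=B$ gives its *facet* $x_B\in\mathcal P^q(B)$.

**Definition 2.** Let $L$ be a line, $v\in L$ and $P\in\mathcal P^{q-1}(V/L)$. The *prism* $v\times P\in\mathcal P^q(V)$ with *axis* $L$ has value $v\wedge P(F/L)$ on flags with $L\subset F_q$, and value zero on other flags. A *relation* is an element of
$$
Y(V):=\ker\Big(\bigoplus_LL\otimes\mathcal P^1(V/L)\to\mathcal P^2(V)\Big).
$$
If $V$ is Euclidean, a relation is *circular* if, for some $p\in V$, all its axes are spanned by unit vectors $v$ with $\langle p,v\rangle=1$.

The prisms with axis $L$ are exactly the elements supported on flags with $L\subset F_q$. To cancel an interval, we want to replace each prism by its cross-section, weighted by its length. We must show that every relation then becomes zero.

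For $n=2$, a prism is a parallelogram with a marked side. The relations are generated by pairs of parallelograms of equal area, and these are circular.

For $n=3$, take vectors in general position with $v_0+v_1+v_2+v_3=0$. Let $P_i$ be the triangle in $V/\mathbb Rv_i$ whose edge vectors are the other three. Then $\sum v_i\otimes P_i$ is a relation, because the faces $v_i\wedge v_j$ and $v_j\wedge v_i$ cancel. Its four axes do not usually lie on a circular cone. Nevertheless the following holds.

**Theorem 2.** *In a Euclidean space of dimension at least two, every relation is a sum of circular relations.*

We prove this in Section IV. Here we show why circular relations are harmless, and set up the projections used later.

### A. Recovering an Element from Its Facets

Let $e\ne0$, and let $\pi:V\to Z:=V/\mathbb Re$ be the projection.

**Lemma 1.** *Let $n>q\ge1$. A finitely supported family $x_B\in\mathcal P^q(B)$, indexed by the hyperplanes $B\not\ni e$, consists of facets of some $x\in\mathcal P^q(V)$ if and only if $\sum\pi x_B=0$. Then $x$ is unique up to a prism with axis $\mathbb Re$, and hence unique if $q=1$. Each $F_q$ in its support either contains $e$ or occurs in some $x_B$.*

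*Proof:* By (B1), applied to $V/F_q$, the family determines the part $x'$ of $x$ with $e\notin F_q$. Since each $x_B$ is a cycle, the boundary $dx'$ in $C_q(V)$ is supported on subspaces containing $e$. Its projection to $C_q(Z)$ is $\pm\sum\pi x_B$.

The remaining part of $x$ must lie in the subcomplex $e\wedge C_{q-1}(Z)$, which projects to zero. So the condition is necessary. If it holds, then $dx'$ is a cycle of this subcomplex. It is a boundary there by (B2), and this supplies the remaining part. ∎

### B. Circular Relations

**Lemma 2.** *A circular relation $y$ has class zero in $\big(\bigoplus_LL\otimes\mathcal P^1(V/L)\otimes\det\big)_{O(V)}$.*

*Proof:* If $|p|\le1$ there is at most one axis, and $y=0$. Assume $|p|>1$.

Let $E$ be Euclidean of dimension at least two, and let $0\ne e\in E$. In Lemma 1 the facet $e^\perp$ is determined by the others, so
$$
\mathcal P^1(E)\cong\bigoplus_{B\not\ni e,\ B\ne e^\perp}\mathcal P^1(B).
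$$
Apply this to $E=L^\perp$, with $e$ the projection of $p$. Then repeat inside each $B$, again with the projection of $p$.

We find that restriction of functions identifies the sum of the $L\otimes\mathcal P^1(V/L)$, over the lines of the cone, with $\bigoplus_F\Lambda^2F_2$. Here $F$ runs over the complete flags for which $F_1$ lies on the cone and the projections of $p$ to $F_1,\ldots,F_n$ have strictly increasing lengths. This identification commutes with the isometries fixing $p$.

For such a flag, $F_2$ contains exactly two unit vectors $v,v'$ with inner product $1$ against $p$. Let $r$ be the reflection in $(v-v')^\perp$. It fixes $p$, exchanges $v$ and $v'$, preserves $F_2,\ldots,F_n$, and acts as $-1$ on $\Lambda^2F_2$. Since $y$ is a relation, its values at $F$ and $rF$ sum to zero. Thus $y$ is a sum of terms $f+rf$, each of which vanishes in the twisted coinvariants. ∎

### C. Projecting Sums of Prisms

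Let $n\ge3$, and put
$$
\mathcal F:=\bigoplus_{L\ne\mathbb Re}\pi L\otimes\mathcal P^1(Z/\pi L).
$$
Each element of $\mathcal F$ has a *prism sum* in $\mathcal P^2(Z)$. For a set $\mathcal L$ of lines, let $\mathcal R(\mathcal L)\subset\mathcal F$ be the span of the elements that have prism sum zero and are supported on lines of $\mathcal L$ in a single hyperplane $B\not\ni e$.

Suppose that $x\in\mathcal P^2(V)$, and that each facet with $B\not\ni e$ is written as $x_B=\sum_Lv_L\times P_{L,B}$, with axes in $\mathcal L$. Let $j(x)\in\mathcal F$ have $L$-component $\pi v_L\otimes\sum_B\pi P_{L,B}$.

**Lemma 3.** *The prism sum of $j(x)$ is zero. Its class modulo $\mathcal R(\mathcal L)$ depends only on $x$, and vanishes if and only if $x$ is a sum of prisms with axes in $\mathcal L\cup\{\mathbb Re\}$.*

*Proof:* The first claim follows from Lemma 1. Changing the expressions for the facets changes $j(x)$ by precisely the elements of $\mathcal R(\mathcal L)$.

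By Lemma 1 in $V/L$, the $L$-component of $j(x)$ vanishes exactly when the $P_{L,B}$ are the facets of some $P_L\in\mathcal P^1(V/L)$. So $j(x)=0$ for some choice of expressions exactly when, for some $P_L$, all the facets $B\not\ni e$ of $x-\sum v_L\times P_L$ vanish. This says that the difference is a prism with axis $\mathbb Re$. ∎

If we split $V=Z\oplus\mathbb Re$, then the hyperplanes $B\not\ni e$ are the graphs of the forms $\lambda\in Z^*$. Shearing makes $\mathcal F$ a module over the group ring $\mathbb R[Z^*]$. The space $\mathcal R(\mathcal L)$ is spanned by those elements $[\lambda]y$, with $y\in Y(Z)$, whose lines belong to $\mathcal L$.

## IV. Relations Among Prisms

### A. An Eigenvalue Lemma

Let $N$ be a real vector space and $I$ the augmentation ideal of $\mathbb R[N]$. For a prime ideal $\mathfrak p\ne I$, the set
$$
U(\mathfrak p):=\{a\in N:[ta]-1\in\mathfrak p\text{ for all }t\in\mathbb R\}
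$$
is a proper subspace. For a vector space $T$, let $\delta_0$ act on $\mathbb R[N]\otimes T$ by $[a]\otimes\tau\mapsto[2a]\otimes\tau$.

**Lemma 4.** *Let $M'\subset M\subset I\otimes T$ be $\delta_0$-stable submodules, with $(M/M')_{\mathfrak p}=0$ for every $\mathfrak p\ne I$. Then each $[a]$ is locally unipotent on $M/M'$. Moreover, each element of $M/M'$ is killed by a product of operators $\delta_0-2^i$ with $i\ge1$.*

*Proof:* The annihilator of any element has radical containing $I$, which proves the first claim.

Any element of $M$ lies in some $M_0=I_0\otimes T_0$, where $I_0$ is the augmentation ideal of a finitely generated subgroup and $\dim T_0<\infty$. The group ring of this subgroup is Noetherian. Hence the submodule $(M\cap M_0)/(M'\cap M_0)$ of $M_0/(M'\cap M_0)$ is killed by a power of $I_0$. By the Artin–Rees lemma, it embeds $\delta_0$-equivariantly in a quotient of $(I_0/I_0^s)\otimes T_0$ for large $s$. Finally, $\delta_0$ acts on $I_0^i/I_0^{i+1}$ as $2^i$. ∎

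### B. The Prism Complex

The *prism complex* has in position $a$ the term
$$
\bigoplus_{\dim A=a}\mathrm{St}(A)\otimes\Lambda^aA\otimes\mathcal P^{q-a}(V/A). \tag{3}
$$
For each hyperplane $A'\subset A$, its differential restricts $\mathrm{St}(A)$ to $\mathrm{St}(A')$ and forms a prism in $V/A'$ with axis $A/A'$.

**Theorem 3.** *The prism complex is exact in positions $a\le q-2$. In particular, prisms span $\mathcal P^q(V)$ when $q\ge2$.*

*Proof:* For $A\subset B$ with $a=\dim A\le q$, put $\Lambda^q(A,B):=\Lambda^aA\wedge\Lambda^{q-a}B$. (This is a coefficient system of the kind studied by Ronan and Smith [20].) Let $K_q(V)$ be the total complex of
$$
\bigoplus_{A\subset B}\mathrm{St}(A)\otimes\Lambda^q(A,B)\otimes\mathrm{St}(V/B).
$$
It is graded by $\dim A+\operatorname{codim}B$, and its two differentials shrink $A$ and enlarge $B$. By (B2), the inclusion of (3), shifted by $n-q$, is a quasi-isomorphism. We prove by induction on $n$, for all $q$, that
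$$
H_iK_q(V)=0\quad\text{for }i<n-1. \tag{4}
$$
This is trivial for $n\le1$.

*1) Reduction of the dimension.* Write $V=Z\oplus\mathbb Re$ and $m=n-1$. The elements with coefficient divisible by $e$ form a subcomplex, with coefficients $\Lambda^q(A+\mathbb Re,B)$ for $B\ni e$. This subcomplex is acyclic, since (B1) cancels each $A\ni e$ against its hyperplanes not containing $e$.

In the quotient, the terms with $e\in B$ form a subcomplex $K'_q(Z)$. The lifts of $A\subset Z$ are the graphs of linear forms on $A$, so $K'_q(Z)$ is $K_q(Z)$ with the term $(A,B)$ tensored by $\mathbb R[A^*]$. By (B1) for $V/B$, the terms with $e\notin B$ give one copy of $K_q(Z)[1]$ for each hyperplane not containing $e$. By (B1) again, the differential between these two parts is, up to signs, the restriction map
$$
\varphi_Z:\mathbb R[Z^*]\otimes K_q(Z)\to K'_q(Z).
$$
Hence
$$
K_q(V)\simeq\operatorname{cone}(\varphi_Z)\simeq(\ker\varphi_Z)[1],\qquad\ker\varphi_Z\subset I\otimes K_q(Z). \tag{5}
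$$

We also need the dual statement, obtained from the correspondence $(A,B)\mapsto(B^\perp,A^\perp)$ between $K_q(Z)$ and $K_{m-q}(Z^*)$. Let $H\subset Z$ be a hyperplane. Discarding the terms with $A\subset H$ gives a surjection
$$
K_q(Z)\to\bigoplus_{L\not\subset H}K_{q-1}(Z/L)[1]=\mathbb R[H]\otimes K_{q-1}(H)[1]. \tag{6}
$$
A cycle on the right lifts to a cycle on the left if each of its terms $(A,B)$ vanishes under $\mathbb R[H]\to\mathbb R[H/B]$.

*2) Localization.* Let $\mathfrak p\ne I$ be a prime of $\mathbb R[Z^*]$. We claim that $H_i(\operatorname{cone}\varphi_Z)_{\mathfrak p}=0$ for $i<m$.

Choose $z_0\ne0$ in $Z$ annihilated by $U(\mathfrak p)$, and a hyperplane $H\not\ni z_0$. If $z_0\notin A$, then some $\lambda\in A^\perp$ has $[\lambda]-1\notin\mathfrak p$, and so $\mathbb R[A^*]_{\mathfrak p}=0$. In particular, the terms with $A\subset H$ disappear. Thus $K'_q(Z)_{\mathfrak p}$ is the localization of
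$$
\bigoplus_{L\not\subset H}\mathbb R[Z^*]\otimes_{\mathbb R[L^\perp]}K'_{q-1}(Z/L)[1].
$$
By (5) and the induction hypothesis, $\varphi_{Z/L}$ is surjective on homology in degrees at most $m-2$, and its source has no homology below degree $m-2$. Therefore $K'_q(Z)_{\mathfrak p}$ has no homology below degree $m-1$. In degree $m-1$, its homology is generated by cycles $y\in K_{q-1}(H)$ of degree $m-2$, placed at lines $L=\mathbb Rz$ with $z\in z_0+H$.

We may take $y$ in the prism complex, so that its terms have $\dim A=q-2$ and $\dim B=q-1$. Choose a generic vector $x_B\in B$ for each $B$ that occurs. Then $\prod_B(1-[x_B])\,y$ lifts through (6) to a cycle of $K_q(Z)$.

Besides $y$, this product consists of translates of $y$ by nonempty sums $x$ of the $x_B$. They involve the subspaces $A+\mathbb R(z+x)$. Since $\dim B>\dim A$, the generic choice ensures that none of these contains $z_0$. So the lifted cycle maps to $y$ in $K'_q(Z)_{\mathfrak p}$.

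Thus $(\varphi_Z)_{\mathfrak p}$ is surjective on $H_{m-1}$. Its source has no lower homology, by induction, and the claim follows.

*3) Eigenvalues.* Let $i<n-1$. The linear map that doubles $e$ and fixes $Z$ acts in (5) as $\delta_0$. By Lemma 4, it is locally finite on $H_iK_q(V)$, with eigenvalues among $2,4,8,\ldots$.

This applies to each of the $n$ commuting maps that double one vector of a basis. Their product is the scalar $2$, which acts as $2^q$. So the homology vanishes if $q<n$. If $q\ge n$, it vanishes because the cone in (5) is zero. ∎

### C. Passage to a Lorentzian Space

Let $V$ now be a Lorentzian space of dimension $k$. For any unit timelike vector $p$ we may write $V=Z\oplus\mathbb Rp$, with quadratic form $|z|^2-t^2$. The null lines in the graph of $\lambda\in Z^*$ project to the circular cone $|\lambda(z)|=|z|$. This is the link with Theorem 2.

Let $G=G_V$ be the group of isometries preserving the direction of time, and let $G^0$ be its identity component, which has index two. Call a subspace a *flat* if it contains a timelike vector.

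For a flat $U$, let $X(U)\subset\mathcal P^2(U)$ consist of the elements supported on flags in which $F_2$ is a flat. A prism is *null* or *timelike* if its axis is. Define
$$
Q(U):=X(U)/\{\text{elements of }X(U)\text{ that are sums of null prisms}\}.
$$
Then $Q(U)=0$ for $\dim U\le2$. Taking the sum of the facets makes
$$
Q_\bullet(V):=\bigoplus_{U\subset V}Q(U)
$$
a complex graded by $\dim U$. Let $W(V)\subset Q(V)$ be its top homology. It consists of the classes all of whose facets are sums of null prisms.

*Remark 1:* Let $k\ge3$. Every prism $v\times P\in\mathcal P^2(Z)$, with $|v|=1$, is the projection of a null prism in $X(B)$ for some hyperplane $B\not\ni p$. Indeed, take $B$ to be the graph of a generic $\lambda$ with $\lambda(v)=1$. A plane spanned by $v$ and $f\perp v$ lifts to a flat whenever $\lambda(f)\ne0$.

**Lemma 5.** *(a) The map $Q(V)\to\bigoplus_{B\not\ni p}Q(B)$ is surjective. (b) Timelike prisms span $X(V)$.*

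*Proof:* Both statements are clear for $k\le2$, so let $k\ge3$.

(a) Given $x_B\in X(B)$, write $\sum\pi x_B$ as a sum of prisms, using Theorem 3. Lift these prisms by Remark 1 and subtract them from the family $(x_B)$. Lemma 1 now gives the required element of $X(V)$.

(b) Let $x\in X(V)$, and let $\mathcal T$ be the set of timelike lines. By induction, the facets of $x$ are sums of timelike prisms. Form $z=j(x)$ from these expressions, with $e=p$. By Lemma 3 we must show that $z\in\mathcal R(\mathcal T)$.

Theorem 3 and Lemma 3, applied to the set of all lines, give $z=\sum[\lambda_i]y_i$ with $y_i\in Y(Z)$. Choose $\mu\in Z^*$ generic and so large that $[s\mu]z$ and all the $[s\mu+\lambda_i]y_i$ have only timelike lines, for every integer $s\ge1$. Then $[s\mu]z\in\mathcal R(\mathcal T)$ for $s\ge1$. It therefore suffices to show that $([\mu]-1)^hz\in\mathcal R(\mathcal T)$ for large $h$.

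Consider one term $v\otimes P$ of $z$, placed at the line spanned by $v+tp$. There is a relation $y\in Y(Z)$ whose component at $\mathbb Rv$ is $v\otimes P$. To construct it, view $P$ in a complement of $\mathbb Rv$, and choose a generic vector $x_E$ on each line $E=F_1$ in its support. Put
$$
y:=\sum_J(-1)^{|J|}\Big(v+\sum_{E\in J}x_E\Big)\otimes P,
$$
where $J$ runs over all sets of these lines. The contributions of a line $E$ cancel between $J$ and $J\cup\{E\}$.

Let $L_1,\ldots,L_r$ be the other axes of $y$. For $h\ge r$, choose forms $\nu_1,\ldots,\nu_h$ with $\nu_i(v)=\mu(v)$, such that $\nu_i$ vanishes on $L_i$ for $i\le r$. Choose $\lambda$ with $\lambda(v)=t$ that is very large on every $L_i$. Then $[\lambda]\prod_i([\nu_i]-1)\,y$ is $([\mu]-1)^h$ times our term. Each summand in its expansion has only timelike lines, so it lies in $\mathcal R(\mathcal T)$. ∎

### D. Inscribed Boxes

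**Lemma 6.** *The group $G^0$ acts trivially on $W=W(V)$.*

*Proof:* We may assume $k\ge3$.

*1) A Euclidean chart.* Fix a null line $\xi=\mathbb Re$. The Euclidean space $N=\xi^\perp/\xi$, of dimension $d=k-2$, is identified with the unipotent radical of the stabilizer of $\xi$. It acts simply transitively on the other null lines. Choosing an origin identifies these lines with the points $a\in N$, and their images in $V/\xi$ are spanned by the vectors $(1,a)$. Every sphere in $N$ is cut out by a hyperplane $B\not\ni e$.

The part of $\mathcal F$ supported on null lines is $\mathbb R[N]\otimes\mathcal P^1(N)$. An element with prism sum zero lies in $I\otimes\mathcal P^1(N)$, as one sees by summing over parallel flags. Let $\mathcal R$ denote $\mathcal R(\mathcal L)$ for the set of null lines. Lemma 3 gives an injection
$$
j:W\hookrightarrow(I\otimes\mathcal P^1(N))/\mathcal R, \tag{7}
$$
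which commutes with the stabilizer of $\xi$.

*2) The relation given by a box.* Let $a_1,\ldots,a_d$ be an orthogonal basis of $N$. For $s\in\{\pm1\}^d$, put $v_s=\sum s_ia_i$. Let $\Delta_s$ be the class (2) of the orthoscheme with vertices $0,\ s_1a_1,\ s_1a_1+s_2a_2,\ldots,v_s$. We claim that
$$
\sum_s[tv_s]\otimes\Delta_s\in\mathcal R\quad\text{for all }t\in\mathbb R. \tag{8}
$$

Take $t=1$. The points $v_s$ lie on a sphere, so we need only check that the prism sum vanishes. Consider the edge $b=s_{i+1}a_{i+1}+\cdots+s_la_l$ of $\Delta_s$, and obtain $s'$ by reversing these signs. Then $v_{s'}=v_s-2b$, and the corresponding edge of $\Delta_{s'}$ is $-b$. The remaining vertices give the same lines modulo $b$. So the two contributions cancel.

Scaling the box gives (8) for $t\ne0$, and applying the augmentation gives it for $t=0$.

We now eliminate terms as in Wilson's treatment of functional equations [21]. If $\rho(t)=\sum_s[tv_s]m_s$ lies in $\mathcal R$ for all $t$, then so does
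$$
[-\tau v_{s'}]\rho(t+\tau)-\rho(t)=\sum_s[tv_s]\big([\tau(v_s-v_{s'})]-1\big)m_s,
$$
in which the term $s'$ is absent. Eliminate all terms except $\Delta=\Delta_{(1,\ldots,1)}$. With $a_J=\sum_{i\in J}a_i$, we obtain
$$
\prod_{J\ne\emptyset}([t_Ja_J]-1)\otimes\Delta\in\mathcal R\quad\text{for all real }t_J. \tag{9}
$$

Every simplex is a signed sum of orthoschemes, obtained by projecting a generic point $o$ to the affine hulls of its faces. A flag of faces with vertex $v$ and adapted orthonormal frame $f_1,\ldots,f_d$ gives the edges $a_i=\langle o-v,f_i\rangle f_i$. Hence (9) has two consequences.

- (i) Each $w\in W$ is killed by a product $\prod(1-u_i)$, where the $u_i\in N$ lie in an open half-space bounded by a hyperplane through $0$.
- (ii) Let $\mathfrak p\ne I$, and suppose that no frame vector $f_i$ of a simplex lies in $U(\mathfrak p)$. Then no $a_J$ lies in $U(\mathfrak p)$, so the simplex vanishes in $((\mathbb R[N]\otimes\mathcal P^1(N))/\mathcal R)_{\mathfrak p}$.

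*3) Removal of the genericity condition.* Fix $\mathfrak p\ne I$ and $w\in W$. We show that
$$
\Sigma:=\{g\in G^0:gw\ne0\text{ in }W_{\mathfrak p}\}
$$
is empty.

Write the facets of a representative of $w$ as sums of null prisms over simplices. This involves finitely many flags. For generic $g$, the element $j(gw)$ is a combination of translates of the projected simplices, whose frame vectors are, up to scale, polynomial functions of $g$. None of them lies identically in $U(\mathfrak p)$, because we may follow $g$ by a rotation of $N$. (If $d=1$, then $U(\mathfrak p)=0$.) By (ii), $\Sigma$ is not Zariski dense in the irreducible group $SO_k(\mathbb C)$.

Suppose that $\Sigma\ne\emptyset$, and let $\Gamma_1,\ldots,\Gamma_r$ be the components of largest dimension of its Zariski closure. The identity component $H_i$ of $\{h\in G^0:\Gamma_ih=\Gamma_i\}$ is a proper subgroup of $G^0$. Di Scala and Olmos [22] proved that no proper connected Lie subgroup of $G^0$ acts irreducibly on $V$. So $H_i$ preserves a subspace $U_i$ with $0\ne U_i\ne V$.

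Let $\eta$ be any null line, and apply (i) in the chart at $\eta$. This gives $w=\sum_{J\ne\emptyset}\pm u_Jw$, where $u_J=\prod_{i\in J}u_i$. Therefore $\Sigma\subset\bigcup_{J\ne\emptyset}\Sigma u_J^{-1}$, and each $\Gamma_i$ is carried by some $u_J$ onto one of $\Gamma_1,\ldots,\Gamma_r$.

Iterating, we find $\Gamma_iu=\Gamma_i$ for some $i$ and some nonempty product $u$ of the $u_J$. The half-space condition gives $u\ne1$. The stabilizer of $\Gamma_i$ is algebraic, so $H_i$ contains the one-parameter group through $u$. Now $(\log u)^2$ has image $\eta$ and kernel $\eta^\perp$, and it preserves $U_i$. Hence $\eta\subset U_i$ or $\eta\subset U_i^\perp$.

Finitely many proper subspaces cannot cover the light cone. This contradiction proves that $W_{\mathfrak p}=0$.

*4) Eigenvalues.* Let $\delta\in G$ be the boost that acts on $V/\xi$ by $(1,a)\mapsto\frac12(1,2a)$. It acts in (7) as $\frac12\delta_0$. By Lemma 4, it is locally finite on $W$, with eigenvalues among $1,2,4,\ldots$. But $\delta$ is conjugate to $\delta^{-1}$ in $G$, so its only eigenvalue is $1$.

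By the same lemma, each $u\in N$ is locally unipotent on $W$, so it has a logarithm there. Since $\delta u\delta^{-1}=u^2$, this logarithm doubles generalized eigenvalues of $\delta$, and must be zero. Thus $N$ acts trivially, and its conjugates generate $G^0$. ∎

### E. Time Reversal

For timelike $p$, let $r_p$ be the reflection in $p^\perp$. The scalar $-1$ acts trivially on every $Q(U)$, so $r_p$ acts in the same way as $-r_p\in G$. The latter has determinant $(-1)^{k-1}$.

For a flat $U\ni p$, let $Q_p(U)\subset Q(U)$ consist of the classes whose facets not containing $p$ vanish. These spaces form a subcomplex $Q_{p,\bullet}(V)$. Filter the quotient complex by $\dim(U+\mathbb Rp)$. Its graded pieces are the maps
$$
Q(U)/Q_p(U)\to\bigoplus_{B\subset U,\ B\not\ni p}Q(B),
$$
which are isomorphisms by Lemma 5(a). Therefore
$$
Q_{p,\bullet}(V)\simeq Q_\bullet(V). \tag{10}
$$

**Lemma 7.** *The reflection $r_p$ acts as $-1$ on $Q_p(V)$.*

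*Proof:* We use induction on $k$, and prove at the same time:

- (a) $H_*Q_\bullet(V)$ is zero if $k$ is odd, and $G$ acts on it by $\det$ if $k$ is even;
- (b) for even $k$, $H_iQ_\bullet(V)=0$ when $i<k/2+2$;
- (c) for even $k$, $H_i(G;\det)=0$ when $i<k/2$.

Everything is clear for $k\le2$. Let $k\ge3$.

Let $D$ be an equivariant functor from flats to complexes. Filter its homotopy colimit over the proper flats by the dimension of the smallest flat in a chain. By (B1), the graded pieces are
$$
\bigoplus_{\dim U=u}D(U)\otimes\mathrm{St}(V/U)[k-u-1],\qquad1\le u<k. \tag{11}
$$
Each piece is induced from the stabilizer $G_U\times O(U^\perp)$, and $G_U$ acts trivially on $\mathrm{St}(V/U)$. We use this for $D=\mathbb R$ and $D=Q_\bullet$. In both cases the central element $-1\in O(U^\perp)$ acts trivially. So the pieces with $k-u$ odd have no $G$-homology after twisting by $\det$.

For (c), take $D=\mathbb R$. The poset of proper flats is $(k-3)$-connected, so its twisted equivariant homology surjects onto $H_i(G;\det)$ for $i\le k-2$. Only even $u$ contribute, and they do so in degrees at least $u/2+k-u-1\ge k/2$.

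For $D=Q_\bullet$, the homotopy colimit is the part $Q_{<k}$ of $Q_\bullet(V)$ of degree less than $k$. This is because the proper flats containing a given one form a contractible poset. By (a), only even $u$ contribute. If $k$ is even, they do so in degrees at least $(u/2+2)+(k-u-1)\ge k/2+2$. Since $k\ge k/2+2$, this proves (b).

By (10) and induction, every $r_p$ acts as $-1$ on $H_iQ_\bullet(V)$ for $i<k$. The products $r_pr_{p'}$ generate $G^0$, so $G^0$ acts trivially there. As $-r_p\in G^0$ exactly when $k$ is odd, we obtain (a) in degrees $i<k$.

It remains to treat $W=H_kQ_\bullet(V)$. Let $\chi$ be the trivial character, or let $\chi=\det$ with $k$ odd. These are the characters of $G/G^0$ with $\chi(-r_p)=1$. We claim that
$$
H_k(G;Q_\bullet(V)\otimes\chi)=0. \tag{12}
$$
First, $H_0(G;Q(V)\otimes\chi)=0$ by Lemma 5(b), because $r_p$ negates every prism with axis $\mathbb Rp$. Second, $H_k(G;Q_{<k}\otimes\chi)=0$. For trivial $\chi$, statements (a)–(c) show that (11) contributes only in degrees at least
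$$
(u/2+2)+u/2+(k-u-1)=k+1.
$$
For $\chi=\det$ and $k$ odd, every even $u$ has $k-u$ odd and contributes nothing. These two facts prove (12).

The groups $H_iQ_\bullet(V)$ with $i<k$ vanish if $k$ is odd. If $k$ is even, then by (b) and (c) they contribute to $H_*(G;Q_\bullet(V))$ only in degrees at least $k+2$. In either case $(W\otimes\chi)_G$ injects into the group (12), so it is zero. By Lemma 6, $G$ acts on $W$ through $G/G^0$. Hence $r_p=-1$ on $W$, which completes (a).

Finally, let $x\in Q_p(V)$. By induction all the facets of $x+r_px$ vanish, so it lies in $W$. It is fixed by $r_p$, and is therefore zero. ∎

### F. Proof of Theorem 2

Let $Z$ be Euclidean and $y\in Y(Z)$. Form the Lorentzian space $V=Z\oplus\mathbb Rp$, and lift the terms of $y$ to null prisms as in Remark 1. Since $y$ is a relation, Lemma 1 gives an $x\in X(V)$ whose facets not containing $p$ are made up of these lifts.

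The class of $x$ lies in $Q_p(V)$. By Lemma 7, $x+r_px$ is a sum of null prisms. Compute $j(x+r_px)$ from the chosen lifts and their reflections, with $e=p$. By Lemma 3,
$$
j(x+r_px)=\sum_i[\lambda_i]y_i,
$$
where $y_i\in Y(Z)$ and all the lines of $[\lambda_i]y_i$ are null. Thus each $y_i$ is circular. Now project the lines to $Z$. Since $r_p$ acts trivially on $Z$, we obtain $2y=\sum y_i$. ∎

## V. Proof of Completeness

### A. Cancelling an Interval

**Theorem 4.** *For $q\ge1$, multiplication by a unit interval is an isomorphism $\Pi^q_c\to\Pi^{q+1}_c$.*

*Proof:* Let $V=\mathbb R^{c+q+1}$. The map is obtained by taking $\det$-twisted coinvariants of
$$
\bigoplus_LL\otimes\mathcal P^q(V/L)\to\mathcal P^{q+1}(V),
$$
which is surjective by Theorem 3. We must show that its kernel has zero image in the coinvariants of the source.

For $q=1$ this follows from Theorem 2 and Lemma 2.

For $q\ge2$, Theorem 3 shows that the kernel is the image of
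$$
\bigoplus_{\dim A=2}\mathrm{St}(A)\otimes\Lambda^2A\otimes\mathcal P^{q-1}(V/A).
$$
The module $\mathrm{St}(A)$ is spanned by differences of two lines. A reflection of $A$ that exchanges the two lines acts as $-1$ on their difference, on $\Lambda^2A$ and on $\det$. It acts trivially on $V/A$. So these twisted coinvariants vanish. ∎

### B. The Stable Problem

In this subsection tensor products are derived. An *algebra* is an augmented commutative differential graded real algebra, or equivalently an $E_\infty$-algebra. Our algebras have a second grading, the *weight*, and the Koszul sign rule applies to both gradings. We write $\mathbb L$ for the derived indecomposables, that is, the André–Quillen complex at the augmentation. This functor preserves homotopy pushouts.

Let $\mathcal C$ be the category of Euclidean spaces and linear isometric embeddings. Orthogonal sum and exterior product give a map of algebras
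$$
\mathcal A:=\bigoplus_cC_*(O(c);\Lambda^c\mathbb R^c)\longrightarrow\mathcal M:=\operatorname*{hocolim}_{V\in\mathcal C}\Lambda^*V,
$$
where the weight is the exterior degree. Both algebras are $\mathbb R$ in weight zero. They are acyclic in odd weights, where the natural automorphism $-1$ acts as $-1$, so we discard those weights. Put
$$
\mathcal B:=\mathcal M\otimes_{\mathcal A}\mathbb R,\qquad\mathcal B':=\mathbb R\otimes_{\mathcal A}\mathbb R.
$$
The augmentation of $\mathcal M$ gives a map $\mathcal B\to\mathcal B'$.

The normalized bar construction expresses $\mathcal B$ as the homotopy colimit over $V\in\mathcal C$ of the complex with $r$th term
$$
\bigoplus_{V=U_0\perp E_1\perp\cdots\perp E_r}\Lambda^*U_0\otimes\det E_1\otimes\cdots\otimes\det E_r,\qquad E_i\ne0.
$$
Fix the weight $c$ and put $q=\dim V-c$. The Hodge isomorphism $\Lambda^cV\cong\Lambda^qV\otimes\det V$ identifies this complex with (1), twisted by $\det V$. Under it, the inclusion of a hyperplane becomes the formation of a prism. So, by (B2),
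$$
\mathcal B_c\simeq\operatorname*{hocolim}_{V\in\mathcal C}\big(\mathcal P^{\dim V-c}(V)\otimes\det V\big)[c].
$$
Similarly, (B1) gives $\mathcal B'_c\simeq C_*(O(c);\mathrm{St}(\mathbb R^c)\otimes\det)[c]$. Both complexes have no homology below degree $c$, and
$$
H_c(\mathcal B_c)=\varinjlim_q\Pi^q_c=:\Pi_c,\qquad H_c(\mathcal B'_c)=S_c. \tag{13}
$$
The map $\mathcal B\to\mathcal B'$ retains the terms $\Lambda^0U_0$, which are those with $\dim U_0=q$. By (B3), it induces the Dehn invariant $\Pi_c\to S_c$, up to sign.

**Lemma 8.** *The complex $\mathbb L\mathcal M$ is concentrated in weight two. Its homology in degree $i$ is $\Omega^i_{\mathbb R/\mathbb Q}$ for odd $i$, and zero for even $i$.*

*Proof:* Let $\mathcal V$ be the category of finite-dimensional real vector spaces and all linear maps. For a contravariant functor $F$ from $\mathcal V$ to real complexes, put
$$
\Theta(F):=F\otimes_{\mathcal V}\Lambda^*.
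$$
The functor $\Theta$ preserves homotopy colimits and sends $\mathbb R[\operatorname{Hom}(-,E)]$ to $\Lambda^*E$. Both $E\mapsto\mathbb R[\operatorname{Hom}(-,E)]$ and $E\mapsto\Lambda^*E$ take direct sums to tensor products. Hence $\Theta$ is symmetric monoidal for the pointwise tensor product, and it commutes with $\mathbb L$.

Let $\mathrm{Pos}(U)$ be the additive monoid of positive semidefinite forms on $U$. Then $\Theta(\mathbb R[\mathrm{Pos}])$ is the homotopy colimit of $\Lambda^*$ over the category of semidefinite spaces and form-preserving maps. Its product is given by orthogonal sum. The inclusion of $\mathcal C$ in this category has a left adjoint, division by the radical, so it is homotopy cofinal. Thus $\mathcal M\simeq\Theta(\mathbb R[\mathrm{Pos}])$ as algebras.

For an abelian group $N$, we have $\mathbb L\mathbb R[N]=\mathbb R\otimes_{\mathbb Z}N$, in degree zero. The group completion of $\mathrm{Pos}(U)$ is $\operatorname{Sym}^2U^*$. Passing to it localizes the monoid ring at elements of augmentation $1$, and this does not change $\mathbb L$. Therefore
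$$
\mathbb L\mathcal M\simeq\Theta(\mathbb R\otimes_{\mathbb Q}\operatorname{Sym}^2U^*).
$$
In the same way, $\Theta(\mathbb R[U^*])=\Lambda^*\mathbb R$ is free on one generator of weight one. So $\Theta(\mathbb R\otimes_{\mathbb Q}U^*)=\mathbb R$, in weight one and degree zero. Scaling $U^*$ by $t$ acts on it as multiplication by $t$.

Resolve $U^*\otimes_{\mathbb R}U^*$ by the bar complex with terms $U^*\otimes_{\mathbb Q}\mathbb R^{\otimes i}\otimes_{\mathbb Q}U^*$. After tensoring with $\mathbb R$ and applying $\Theta$, we obtain the Hochschild complex of $\mathbb R$ over $\mathbb Q$, in weight two. Its homology is $\Omega^i_{\mathbb R/\mathbb Q}$, by the Hochschild–Kostant–Rosenberg theorem [23].

Exchanging the two copies of $U^*$ reverses the bar complex, which acts on $\Omega^i$ as $(-1)^{i(i+1)/2}(-1)^{i(i-1)/2}=(-1)^i$. It also exchanges two factors of weight one, which gives a further sign $-1$. The symmetric summand therefore consists exactly of the odd degrees. ∎

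### C. Proof of Theorem 1

Put $\Pi=\bigoplus_c\Pi_c$ and $S=\bigoplus_cS_c$. Regrade all complexes by degree minus weight. By (13), $\mathcal B$ and $\mathcal B'$ have no negative homology, and their algebras $H_0$ are $\Pi$ and $S$. Hence $H_0\mathbb L\mathcal B$ and $H_0\mathbb L\mathcal B'$ are the ordinary spaces of indecomposables of $\Pi$ and $S$.

Since $\mathbb L$ preserves pushouts, $\mathbb L\mathcal B$ is the cone of $\mathbb L\mathcal A\to\mathbb L\mathcal M$, and $\mathbb L\mathcal B'=\mathbb L\mathcal A[1]$. This gives a triangle $\mathbb L\mathcal M\to\mathbb L\mathcal B\to\mathbb L\mathcal B'$. In the new grading, Lemma 8 says that $H_0\mathbb L\mathcal M=0$, and that $H_{-1}\mathbb L\mathcal M=\Omega^1_{\mathbb R/\mathbb Q}$, in weight two. So there is an exact sequence
$$
0\to\Pi_+/\Pi_+^2\to S_+/S_+^2\to\Omega^1_{\mathbb R/\mathbb Q}. \tag{14}
$$

The bar construction makes $S$ a connected graded commutative Hopf algebra, as in [7]. It lies in even weights, so it is a polynomial algebra [24]. By (14), a minimal homogeneous generating set of $\Pi$ maps to part of a set of polynomial generators of $S$. Hence $\Pi\to S$ is injective.

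By Theorem 4, $\Pi^q_c\cong\Pi_c$ for all $q\ge1$. So every map $\Pi^q_c\to S_c$ is injective, and (B3) completes the proof. ∎

### D. Comments and Consequences

**Corollary 1.** *In every dimension, the following statements hold.*

1. *A polytope $P\subset\mathbb R^n$ can be dissected into a brick if and only if $D_q(P)=0$ for all $q<n$.*
2. *If $P\times[0,1]$ and $P'\times[0,1]$ are equidecomposable, then so are $P$ and $P'$.*
3. *Every polytope that tiles $\mathbb R^n$ by congruent copies can be dissected into a cube.*

*Proof:* The first statement follows from Theorem 1, and the second from Theorem 4 and (B3). Lagarias and Moews [25] proved that the Dehn invariants of a tile vanish, apart from the volume. This gives the third. ∎

Hadwiger's invariants [6] use less information than Definition 1. They sum
$$
\operatorname{vol}_q(f_q)\otimes\theta(f_q,f_{q+2})\otimes\cdots\otimes\theta(f_{n-2},P)
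$$
over chains of faces $f_q\subset f_{q+2}\subset\cdots\subset P$, where each $\theta\in\mathbb R/\pi\mathbb Z$ is a dihedral angle. They are obtained from $D_q$ by taking iterated Dehn invariants of the spherical polytopes. They cannot replace $D_q$ in Theorem 1.

**Corollary 2.** *For every $n\ge5$, there are two polytopes in $\mathbb R^n$ that have the same volume and the same dihedral angle invariants, but are not equidecomposable.*

*Proof:* Regard $\Pi$ as a subalgebra of $S$. Let $\Delta:S_4\to S_2\otimes S_2$ be the Dehn invariant of spherical polyhedra. Its kernel contains $H_3(SU(2);\mathbb R)$, which is nonzero [8, Chaps. 7 and 10]. Choose $z\ne0$ in this kernel.

The last term of (14) has weight two, so $z+s\in\Pi_4$ for some $s\in S_2\cdot S_2=\operatorname{Sym}^2S_2$. For $q=n-4$ we have
$$
\Delta D_q(P)=\sum_{\dim f=n-2}D_q(f)\otimes\theta(f,P),
$$
and so $\Delta s=\Delta(z+s)\in\Pi_2\otimes S_2$.

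The product of two arcs $\alpha,\beta$ is their orthogonal join, and $\Delta(\alpha\beta)=\alpha\otimes\beta+\beta\otimes\alpha$. A symmetric tensor in $\Pi_2\otimes S_2$ lies in $\Pi_2\otimes\Pi_2$. Hence $s\in\Pi_2\cdot\Pi_2$, and $z\in\Pi_4\cong\Pi^{n-4}_4$. Writing this class as $[P]-[P']$ gives the two polytopes. ∎

## VI. Conclusion

We have shown that volume and the generalized Dehn invariants decide equidecomposability in every Euclidean space. The proof reduces all relations among prisms to circular ones, deduces that an interval can be cancelled, and solves the remaining stable problem. It also identifies each graded piece of the Euclidean dissection group with a subspace of the corresponding spherical group $S_c$.

The argument gives no bound on the number of pieces. It does not address the analogous problems for spherical and hyperbolic polytopes.
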